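\documentclass[a4paper,12pt,reqno]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[left=2.5cm,right=2.5cm,bottom=3cm,top=3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\m}{\mathsf m}
\newcommand{\G}{\mathsf G}
\newcommand{\sP}{\mathsf P}
\newcommand{\sS}{\mathsf S}
\newcommand{\sN}{\mathsf N}
\newcommand{\E}{\mathcal E}
\newcommand{\st}{\mathrm{st}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Geometric estimates on symplectic four-manifolds]{Optimal geometric estimates and the Calabi--Yau equation on symplectic four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a symplectic form on a closed four-manifold tame an arbitrary almost complex structure. We show that the almost K\"ahler metrics in its class with bounded $q$-Nash entropy, $q>2$, have bounded potentials and diameter, and satisfy Sobolev and non-collapsing estimates with optimal exponents. As an application, every compact K\"ahler surface has a neighbourhood of almost complex structures on which Donaldson's conjectured estimates and Yau's theorem hold for all volume forms.
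\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}
A K\"ahler metric is determined by its class and its volume form, and by the work of Yau \cite{Y} and Ko\l odziej \cite{K1} it can be estimated in terms of them. Guo, Phong, Song and Sturm \cite{GPSS1,GPSS2,GPSS3} found that an entropy bound on the volume form already controls the diameter, Green's function and Sobolev constant; see also \cite{GT,V}. The optimal exponents were obtained by W.~Zhang and Y.~Zhang \cite{ZZ}. All of this work uses the integrability of the complex structure, starting with the $\partial\bar\partial$-lemma.

Whether the volume form controls the metric without integrability is the analytic question behind Donaldson's program for symplectic four-manifolds \cite{Do}. Let $X$ be a closed connected four-manifold. A \emph{tamed pair} $(J,\Omega)$ consists of an almost complex structure and a symplectic form with $\Omega(v,Jv)>0$ for $v\ne0$. Let $\mathcal K(J,\Omega)$ be the set of $J$-compatible symplectic forms $\omega$ with $[\omega]=[\Omega]$. Each defines an almost K\"ahler metric $\omega(\cdot,J\cdot)$. Donaldson conjectured that a solution $\omega\in\mathcal K(J,\Omega)$ of the Calabi--Yau equation
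\begin{equation}\label{CY}
\omega^2=e^F\Omega^2
\end{equation}
satisfies $C^\infty$ a priori bounds depending only on $J$, $\Omega$ and $F$.

Weinkove \cite{W} solved \eqref{CY} when the Nijenhuis tensor is below a threshold that depends on $F$. Tosatti, Weinkove and Yau \cite{TWY} proved the conjecture for all $F$ under a nonnegative curvature condition, which holds near the Fubini--Study structure on $\mathbb{CP}^2$. They also reduced the general case to an integral bound on an auxiliary function, and this reduction was sharpened in \cite{GP,To}. Cases with symmetry are treated in \cite{TW2,BFV}, and \cite{TW1} is a survey. The related assertion that a tamed $J$ admits some compatible symplectic form, with no prescribed volume form, is the subject of the recent preprint \cite{O}. To our knowledge, for a general $J$ the literature contains no bound on the Sobolev constant or the diameter of solutions of \eqref{CY}, even when $F=0$.

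\subsection{Main results}
For $\omega\in\mathcal K(J,\Omega)$ define $F$ by \eqref{CY}, and for $q>2$, $K>0$ put
\[
\mathcal V(J,\Omega,q,K):=\Big\{\omega\in\mathcal K(J,\Omega):\int_Xe^F\log^q(1+e^F)\,\Omega^2\le K\Big\}.
\]
We write $d^cu=-du\circ J$. The $J$-invariant part of $\Omega$ is denoted by $\omega_X$, and $g_X=\omega_X(\cdot,J\cdot)$ is the reference metric. A constant said to depend on $(J,\Omega)$, or on $F$, can always be chosen uniformly when these data range over a compact set in the $C^\infty$ topology.

Our first theorem places no condition on the Nijenhuis tensor, the curvature or the topology.

\begin{thm}\label{thm-geom}
Let $(J,\Omega)$ be a tamed pair on $X$, let $q>2$, $K>0$, and set $p=\frac{4q}{q+2}$. There are positive constants $C,c$, depending on $J,\Omega,q,K$, such that every $\omega\in\mathcal V(J,\Omega,q,K)$ has the following properties.
\begin{itemize}
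\item[(1)] ($L^\infty$ estimate) $\omega=\Omega+d(d^c\varphi+b)$ for a function $\varphi$ and a $1$-form $b$ with $|\varphi|+|b|_{g_X}\le C$.
\item[(2)] (Sobolev-type inequality) For all $v\in W^{1,2}(X)$,
\begin{equation}\label{sob}
\Big(\int_X|v|^p\omega^2\Big)^{2/p}\le C\int_X\big(|\nabla v|_\omega^2+v^2\big)\,\omega^2 .
\end{equation}
\item[(3)] (Diameter and non-collapsing) $\operatorname{diam}(X,\omega)\le C$, and
\[
\int_{B_\omega(x,R)}\omega^2\ge cR^{\frac{4q}{q-2}}\qquad\text{for all }x\in X,\ R\in(0,1].
\]
\item[(4)] (Poincar\'e inequality and Green's function) Suppose also that $e^F\ge f_0$, where $f_0\ge0$ is continuous and $\{f_0>0\}$ is connected and of full measure. Then, with $C$ depending on $f_0$ as well,
\[
\Big(\int_X|v-\bar v|^p\omega^2\Big)^{2/p}\le C\int_X|\nabla v|_\omega^2\,\omega^2,\qquad
\sup_{x\in X,\,t>0}\ t^{p/2}\int_{\{|G_\omega(x,\cdot)|>t\}}\omega^2\le C .
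\]
Here $\bar v$ is the $\omega^2$-average of $v$, and $G_\omega$ is the Green's function of mean zero.
\end{itemize}
\end{thm}

The exponents are those of \cite{ZZ} for K\"ahler surfaces, and are therefore optimal. Unlike \cite{ZZ}, we do not let the cohomology class degenerate. A hypothesis like that in (4) appears in \cite{GPSS1} and was later removed for K\"ahler metrics \cite{GPSS2,GT,V}. For almost K\"ahler metrics it \emph{cannot} be removed; see Remark \ref{rem-opt}. It holds automatically in the setting of Donaldson's conjecture.

\begin{cor}\label{cor}
The set $\mathcal V(J,\Omega,q,K)$ is precompact in the Gromov--Hausdorff topology. The heat kernels and Laplace eigenvalues of its members satisfy
\[
H_\omega(x,x,t)\le Ct^{-\frac{2q}{q-2}}\quad(0<t\le1),\qquad 1+\lambda_k\ge ck^{\frac{q-2}{2q}}\quad(k\ge1).
\]
\end{cor}

Our second theorem says that Yau's theorem on any K\"ahler surface survives all sufficiently small non-integrable deformations.

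\begin{thm}\label{thm-CY}
Let $(X,J_0,\Omega_0)$ be a compact K\"ahler surface.
\begin{itemize}
\item[(1)] (A priori estimates) Donaldson's conjecture holds on a $C^\infty$ neighbourhood $\mathcal U$ of $(J_0,\Omega_0)$ in the space of tamed pairs. That is, for $(J,\Omega)\in\mathcal U$, every $F\in C^\infty(X)$ and every $k$, a solution $\omega\in\mathcal K(J,\Omega)$ of \eqref{CY} satisfies $\|\omega\|_{C^k}\le C(k,J,\Omega,F)$.
\item[(2)] (Existence and uniqueness) Let $\mathcal H^+\subset H^2(X,\mathbb R)$ be spanned by $[\Omega_0]$ and the real parts of the $J_0$-holomorphic $2$-forms. There is a $C^\infty$ neighbourhood $\mathcal U'$ of $J_0$ such that, for every $J\in\mathcal U'$ and every smooth positive volume form $\mu$, exactly one $J$-compatible symplectic form $\omega$ satisfies $[\omega]\in\mathcal H^+$ and $\omega^2=\mu$.
\end{itemize}
\end{thm}

If $b^+(X)=1$ and $\int_X\mu=\int_X\Omega_0^2$, the solution lies in $[\Omega_0]$. The neighbourhoods do not depend on the volume form. This distinguishes the theorem from \cite{W} and from what the implicit function theorem gives. The conjecture for arbitrary $J$ is not settled here. In that generality we prove Theorem \ref{thm-geom} and an $L^{1+s}$ bound on $\omega$ for some $s>0$, whereas an $L^3$ bound would finish the proof (Section \ref{sect-CY}).

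\subsection{About the proof}
Decompositions $\omega=\Omega+d(d^c\varphi+b)$ go back to \cite{W}. The difficulty is that $db$ is nonlocal in $\varphi$ and has no sign, so $\varphi$ is not uniformly quasi-plurisubharmonic. In Section \ref{sect-ddc} we show that, for a suitable choice of $\varphi$, the form $b$ is bounded on all of $\mathcal K(J,\Omega)$. Its size alone would allow a logarithmic divergence. This is cancelled because the Nijenhuis tensor is antilinear and $\omega$ is closed and positive.

From then on, $db$ is always integrated by parts. In Section \ref{sect-pot} we bound $\varphi$ by comparing $\omega$ with a regularization of itself, to which a logarithmic pole is added at the worst point and scale. This adapts the comparison principle of \cite{BT} and the use of regularization in \cite{De,K2}. In Section \ref{sect-sob} we prove \eqref{sob} on small balls with an auxiliary Monge--Amp\`ere equation, following the idea of \cite{GPT,GPSS1,GP,ZZ}. The bounds on $\varphi$ and $b$ control the error in patching these balls together. Section \ref{sect-CY} combines our estimates with those of \cite{TWY}.

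\section{A $dd^c$-lemma with bounded error}\label{sect-ddc}

Norms, distances $d(x,y)$, balls $B(x,r)$ and volumes $|U|$ without subscript refer to $g_X$, and $dV=\omega_X^2/2$. On $1$-forms we set $J\alpha=-\alpha\circ J$. For a real $2$-form $\Theta$, let $\Theta'$ and $\Theta''$ be its $J$-invariant and $J$-anti-invariant parts. We write $\Theta\ge0$ if $\Theta(v,Jv)\ge0$ for all $v$; this is a condition on $\Theta'$ only.

The wedge product of an invariant and an anti-invariant $2$-form vanishes. The self-dual forms are spanned by $\omega_X$ and the anti-invariant forms. In particular $\Theta^2=(\Theta')^2+|\Theta''|^2dV$. If $\Theta\ge0$, $\Xi\ge0$ and one of them is invariant, then $\Theta\wedge\Xi\ge0$. The form $\alpha\wedge J\alpha$ is invariant, and $0\le\alpha\wedge J\alpha\le|\alpha|^2\omega_X$. With the Nijenhuis tensor $N(v,w)=[Jv,Jw]-J[v,Jw]-J[Jv,w]-[v,w]$, we have
\begin{equation}\label{nij}
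(dd^cu)''=\sN(du),\qquad \sN(\xi):=-\tfrac12\,\xi\big(JN(\cdot,\cdot)\big).
\end{equation}

For $\omega\in\mathcal K(J,\Omega)$ put $\tau=\tr_{\omega_X}\omega$ and
\[
d\sigma=\omega^2,\qquad d\nu=\omega\wedge\Omega=\omega\wedge\omega_X=\tau\,dV .
\]
Both measures have total mass $V=\int_X\Omega^2$, and $|\omega|\le\tau$. In this section constants depend only on $(J,\Omega)$.

\begin{thm}\label{thm-ddc}
There are an absolute integer $k$ and a constant $C$ such that every $\omega\in\mathcal K(J,\Omega)$ can be written as
\begin{equation}\label{decomp}
\omega=\Omega+d(d^c\varphi+b),\qquad |b|\le\kappa(J,\Omega):=C\big(\|N\|_{C^k}+\|\Omega''\|_{C^k}\big).
\end{equation}
\end{thm}

\subsection{Proof of Theorem \ref{thm-ddc}}
Fix a smooth function $0\le\chi\le1$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Fix also a small radius $r_0=r_0(J,\Omega)$, which will be decreased finitely many times. Set
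\[
\m(x,r)=r^{-2}\nu(B(x,r)),\qquad \m(r)=\sup_{x\in X}\m(x,r).
\]
On $B(x,r_0)$ we use normal coordinates $z\in\mathbb C^2\cong(T_xX,J)$, so that $J=J_\st+O(|z|)$.

\subsection*{Step 1: Monotonicity and cancellation}
Part (1) below is Lelong's monotonicity; compare \cite{TW1} for the present setting.

\begin{lem}\label{lem-cancel}
Let $0<s\le r\le r_0$.
\begin{itemize}
\item[(1)] $\m(x,s)\le C\m(x,r)$. In particular $\m(t)\le C$ for all $t>0$.
\item[(2)] For every homogeneous holomorphic quadratic polynomial $Q(z)$,
\[
\Big|\int\chi(|z|/r)\frac{Q(z)}{|z|^4}\,d\nu\Big|\le C\|Q\|\,\m(x,r).
\]
\end{itemize}
\end{lem}

\begin{proof}
Let $\beta=\frac14dd^c_\st|z|^2$ and $\beta^\perp=\beta-d|z|\wedge d^c_\st|z|$. Away from the origin,
\[
dd^c_\st\log|z|^2=4|z|^{-2}\beta^\perp,\qquad dd^c_\st|z|^{-2}=4|z|^{-4}(\beta-2\beta^\perp).
\]
We have $\omega\wedge\beta=(1+O(|z|))\,d\nu$. Since $\beta^\perp$ is semipositive for $J_\st$,
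\begin{equation}\label{almostpos}
\omega\wedge\beta^\perp\ge-C|z|\,\omega\wedge\beta .
\end{equation}
As $\omega$ is closed, $M(r):=r^{-2}\int_{|z|<r}\omega\wedge\beta$ equals $\frac14\int_{|z|=r}\omega\wedge d^c_\st\log|z|^2$. Hence
\begin{equation}\label{jensen}
M(r)-M(s)=\int_{s<|z|<r}|z|^{-2}\,\omega\wedge\beta^\perp .
\end{equation}
By \eqref{almostpos}, $M'\ge-Cr^{-1}(r^2M)'$, so $(1+Cr)^2M(r)$ is nondecreasing. This proves (1). Summing over dyadic annuli, and then using \eqref{almostpos} and \eqref{jensen}, we get
\begin{equation}\label{errors}
\int_{|z|<r}|z|^{-1}d\nu\le Cr\,\m(x,r),\qquad \int_{|z|<r}|z|^{-2}\,|\omega\wedge\beta^\perp|\le C\m(x,r).
\end{equation}

For (2), assume $\|Q\|=1$ and put $\alpha=Q\,\partial_\st|z|^{-2}$. Then $|\alpha|\le C|z|^{-1}$ and
\[
d\alpha=dQ\wedge\partial_\st|z|^{-2}+2\sqrt{-1}\,Q|z|^{-4}(\beta-2\beta^\perp).
\]
Since $\omega$ is smooth, Stokes' formula has no contribution from the origin, and
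\[
\Big|\int\chi(|z|/r)\,d\alpha\wedge\omega\Big|=\Big|\int d\big(\chi(|z|/r)\big)\wedge\alpha\wedge\omega\Big|\le C\m(x,r).
\]
The first term of $d\alpha$ is $O(|z|^{-2})$ and has type $(2,0)$ for $J_\st$. Its product with the $J$-invariant form $\omega$ is therefore $O(|z|^{-1})\,d\nu$. So \eqref{errors} bounds the contributions of this term, of the term containing $\beta^\perp$, and of the difference between $\omega\wedge\beta$ and $d\nu$. What remains is (2).
\end{proof}

\subsection*{Step 2: Construction of $\varphi$ and $b$}
The operator $\Box u=\tr_{\omega_X}dd^cu$ is the Laplacian of $g_X$ plus a vector field, so it has index zero. By the maximum principle, its kernel consists of the constants and its range contains no nonzero constant. Thus for each $f$ there are a unique constant $\mathsf c(f)$ and a unique function $\G f$ of mean zero with $\Box\G f=f-\mathsf c(f)$. The functional $\mathsf c$ is integration against a smooth element of $\ker\Box^*$, so $|\mathsf c(\tau)|\le C$.

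Define $\varphi=\G\tau$. The form $\eta=\omega-\Omega-dd^c\varphi$ is exact and has trace $\mathsf c(\tau)-2$. By \eqref{nij}, its self-dual part is
\[
\eta^+=\big(\tfrac12\mathsf c(\tau)-1\big)\Omega-\tfrac12\mathsf c(\tau)\,\Omega''-\sN(d\varphi).
\]
Let $\G_1$ be the Green operator of the Hodge Laplacian on $1$-forms, and put $b=\G_1d^*\eta$. Then $db=\eta$. Since $\eta$ is closed, $d^*\eta=2d^*\eta^+$. Since $\Omega$ is closed and self-dual, $d^*\Omega=0$. Therefore
\begin{equation}\label{bformula}
b=-\mathsf c(\tau)\,\G_1d^*\Omega''+\sP\tau,\qquad \sP:=-2\,\G_1d^*\sN\,d\,\G .
\end{equation}

Both $\G$ and $\sP$ are classical pseudodifferential operators of order $-2$. In dimension four, the kernel of such an operator is the inverse Fourier transform of its principal symbol plus $O(d(x,y)^{-1})$, and the first derivatives of the kernel are $O(d(x,y)^{-3})$; see \cite[Chapter 7]{Ta}. For $\G$ this gives
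\begin{equation}\label{Gkernel}
\begin{gathered}
|\G(x,y)|\le Cd(x,y)^{-2},\qquad|\nabla_x\G(x,y)|\le Cd(x,y)^{-3},\\
\G(x,y)\le-c\,d(x,y)^{-2}\quad\text{if }d(x,y)\le r_0 .
\end{gathered}
\end{equation}

Identify vectors and covectors by $g_X$. The principal symbol of $\sP$, evaluated on a unit vector $v\in T_xX$, is a constant multiple of
\[
|\xi|^{-4}\,g_X\big(\xi,JN(\xi,v)\big).
\]
Because $N(J\xi,v)=-JN(\xi,v)$, the quadratic form in this expression changes sign under $\xi\mapsto J\xi$. So it is the real part of a holomorphic quadratic polynomial, and in particular it is harmonic. For a harmonic quadratic form $h$ on $\mathbb R^4$, the Fourier transform of $h(\xi)|\xi|^{-4}$ is a constant multiple of $h(z)|z|^{-4}$ \cite[Chapter III, \S3]{St}. Hence
\begin{equation}\label{Pkernel}
\sP(x,\exp_xz)(v)=|z|^{-4}\operatorname{Re}Q_{x,v}(z)+O(|z|^{-1}),
\end{equation}
with $Q_{x,v}$ as in Lemma \ref{lem-cancel}.

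The kernels of $\Box$ and of the Hodge Laplacian have constant dimension, so $\G$ and $\G_1$ depend continuously on $(J,\Omega)$. Also $\sP$ is linear in the tensor $\sN$. Thus $\|Q_{x,v}\|$, the implied constant in \eqref{Pkernel}, and $|\sP(x,y)|$ for $d(x,y)\ge r_0/2$ are at most $C\|N\|_{C^k}$. Now \eqref{decomp} follows from \eqref{bformula}, Lemma \ref{lem-cancel} and \eqref{errors}, with $r=r_0$. \qed

\medskip
We keep this choice of $\varphi$ and $b$ from now on. For $r\le r_0$, define $\varphi_{<r}$ and $b_{<r}$ by inserting the factor $\chi(d(x,y)/r)$ into $\int\G(x,y)\,d\nu(y)$ and $\int\sP(x,y)\,d\nu(y)$. Put $\varphi_{>r}=\varphi-\varphi_{<r}$ and $b_{>r}=b-b_{<r}$. The kernel bounds and Lemma \ref{lem-cancel} give
\begin{gather}
|b_{<r}|\le C\m(r),\qquad\|b_{>r}\|_{C^1}\le Cr^{-1},\label{bsplit}\\
\varphi\le C,\qquad\|d\varphi\|_{L^1(dV)}\le C,\qquad\|\varphi_{<r}\|_{L^1(dV)}\le Cr^2,\qquad|\varphi_{>r}|\le C|\log r|.\label{phisplit}
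\end{gather}

\section{$L^\infty$ estimate on the potential}\label{sect-pot}

In this section and the next, $\omega\in\mathcal V(J,\Omega,q,K)$, and constants depend on $J,\Omega,q,K$. Splitting a Borel set $U$ according to whether $F\le s/2$, we obtain
\begin{equation}\label{entropy}
\sigma(U)\le Ce^{s/2}|U|+Cs^{-q}\qquad(s>0).
\end{equation}
The entropy bound is used only through this inequality.

For $1$-forms write $\langle\alpha_1,\alpha_2\rangle=\alpha_1\wedge J\alpha_2\wedge\omega$. This is a symmetric positive pairing with values in $4$-forms, and $\langle\alpha,\alpha\rangle=\langle J\alpha,J\alpha\rangle\le|\alpha|^2d\nu$. Set
\[
\E(v)=\int_X\langle dv,dv\rangle=\frac12\int_X|\nabla v|^2_\omega\,d\sigma .
\]

\begin{thm}\label{thm-pot}
We have $\m(r)\le C|\log r|^{-q/2}$ for $r\le r_0$, and $|\varphi|\le C$. Moreover, every Lipschitz function $v$ satisfies
\begin{equation}\label{trace}
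\int_Xv^2d\nu\le C\E(v)+C\int_Xv^2d\sigma .
\end{equation}
\end{thm}

\subsection{Proof of Theorem \ref{thm-pot}}
\subsection*{Step 1: Comparison, barriers and smoothing}

\begin{lem}\label{lem-comp}
Suppose $\omega=\Theta+d(d^c\psi+\alpha)$ with smooth data, and $\Theta\ge\lambda|\alpha|^2\omega_X$ for a constant $\lambda>0$. Then:
\begin{itemize}
\item[(1)] for $t\in\mathbb R$ and $h=\min\{1,e^{-\lambda(\psi+t)}\}$, we have $\int_Xh\,\Theta\wedge\omega\le2\int_Xh\,d\sigma$;
\item[(2)] for Lipschitz $v$,
\[
\int_Xv^2e^{-\lambda\psi}\,\Theta\wedge\omega\le2\int_Xv^2e^{-\lambda\psi}d\sigma+\frac4\lambda\int_Xe^{-\lambda\psi}\langle dv,dv\rangle .
\]
\end{itemize}
\end{lem}

\begin{proof}
Put $a=d\psi-J\alpha$, so that $Ja=d^c\psi+\alpha$. For any Lipschitz $h$, Stokes' formula gives
\[
\int_Xh\,\Theta\wedge\omega-\int_Xh\,d\sigma=\int_X\langle dh,a\rangle .
\]
By hypothesis, $\lambda\langle\alpha,\alpha\rangle\le\Theta\wedge\omega$. In case (1), almost everywhere $dh$ is $0$ or $-\lambda h\,d\psi$. Hence $\langle dh,a\rangle\le\frac\lambda4h\langle\alpha,\alpha\rangle\le\frac14h\,\Theta\wedge\omega$. For (2) take $h=v^2e^{-\lambda\psi}$. Then
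\[
e^{\lambda\psi}\langle dh,a\rangle=\langle2\,dv-\lambda vJ\alpha,va\rangle-\lambda\langle va,va\rangle
\le\frac2\lambda\langle dv,dv\rangle+\frac12v^2\,\Theta\wedge\omega .
\]
In both cases the last term is absorbed on the left.
\end{proof}

The next barrier is a smoothed form of Chirka's function; see \cite{IR}.

\begin{lem}\label{lem-bar}
For $x\in X$ and $r\le r_0$ there is a smooth function $u_{x,r}$ on $B(x,r_0)$ with
\[
2\log r\le u_{x,r}\le0,\qquad dd^cu_{x,r}\ge\frac{r^2}{(|z|^2+r^2)^2}\,\omega_X .
\]
Its $C^2$ norm on $\{|z|\ge r_0/2\}$ is at most $C$.
\end{lem}

\begin{proof}
Let $s=(|z|^2+r^2)^{1/2}$ and $u=\log s^2+\Lambda s$. With respect to $J_\st$ we have $dd^c_\st u\ge(4r^2s^{-4}+\Lambda s^{-1})\beta$. For a Euclidean unit vector $v$,
\[
|dd^cu(v,Jv)-dd^c_\st u(v,J_\st v)|\le C(|z||D^2u|+|Du|)\le C_0(s^{-1}+\Lambda).
\]
Take $\Lambda=2C_0$, and then take $r_0$ so small that $2C_0s\le1$ and $u\le0$.
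\end{proof}

Choose vector fields $Z_1,\dots,Z_l$ that span every tangent space and satisfy $\sum|Z_i|^2\le1$. For $\rho\le r_0$ and $\xi$ in the unit ball of $\mathbb R^l$, the map $\Phi_\xi(x)=\exp_x(\rho\sum\xi_iZ_i(x))$ is a diffeomorphism which is $C\rho$-close to the identity in $C^1$. Let $\sS_\rho\alpha$ be the average of $\Phi_\xi^*\alpha$ over $\xi$. This operator commutes with $d$. For functions $f$ and forms $\alpha$ it satisfies
\begin{equation}\label{smooth}
\begin{gathered}
\sS_\rho|f|(x)\le C\rho^{-4}\int_{B(x,\rho)}|f|\,dV,\qquad\|\sS_\rho f-f\|_{L^1(dV)}\le C\rho\|df\|_{L^1(dV)},\\
|\sS_\rho f-f|\le\rho\sup|df|,\qquad|\sS_\rho\alpha-\alpha|\le C\rho\|\alpha\|_{C^1}.
\end{gathered}
\end{equation}
Split $d\Phi_\xi=T+\bar T$ into its complex linear and antilinear parts, so that $|\bar T|\le C\rho$. As $\omega$ is $J$-invariant, the cross terms cancel in
\[
\Phi_\xi^*\omega(v,Jv)=\omega(Tv+\bar Tv,JTv-J\bar Tv)=|Tv|_\omega^2-|\bar Tv|_\omega^2 .
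\]
Also $d^c\Phi_\xi^*f-\Phi_\xi^*d^cf=2\,df\circ J\bar T$. Averaging over $\xi$ yields
\begin{equation}\label{loss}
\sS_\rho\omega\ge-C\rho^2(\sS_\rho\tau)\,\omega_X\ge-C\m(\rho)\,\omega_X,\qquad
|d^c\sS_\rho f-\sS_\rho d^cf|\le C\rho\,\sS_\rho|df| .
\end{equation}

\subsection*{Step 2: Regularization above the worst scale}
Since $\omega$ is smooth, $\m(x,t)|\log t|^{q/2}$ attains its maximum $\Gamma$ on $X\times(0,r_0]$, say at $(x_0,r)$. We must bound $\Gamma$. By Lemma \ref{lem-cancel}(1), we may assume that $\Gamma\ge1$ and that $\ell=|\log r|$ exceeds any given uniform constant. Put
\[
\gamma=\m(x_0,r)=\Gamma\ell^{-q/2},\qquad\rho=r^{1/2},\qquad R=r^{1/4},\qquad\sS=\sS_\rho .
\]
Then $\rho\le\rho/R=r^{1/4}\le\gamma\le C$. By maximality, $\m(t)\le2^q\gamma$ for $t\le R$. Consequently, for every $x$,
\[
\rho\int_X\frac{d\nu(y)}{(\rho+d(x,y))^3}\le C\sum_{j\ge0}2^{-j}\m(2^j\rho)\le C(\gamma+\rho/R)\le C\gamma .
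\]
Together with \eqref{Gkernel} and \eqref{smooth}, this gives
\begin{equation}\label{grad}
\rho\,\sS|d\varphi|+\rho\,|d\varphi_{>\rho}|+\sS|\varphi_{<\rho}|\le C\gamma .
\end{equation}

Define $\Omega_\rho=\Omega+\sS(\omega-\Omega)$ and $b_\rho=b-\sS b+d^c\sS\varphi-\sS d^c\varphi$. By \eqref{bsplit} at scale $R$ and \eqref{smooth}, we have $|b-\sS b|\le C(\m(R)+\rho/R)\le C\gamma$. So \eqref{smooth}, \eqref{loss} and \eqref{grad} show that
\begin{equation}\label{reg}
\omega=\Omega_\rho+d\big(d^c(\varphi-\sS\varphi)+b_\rho\big),\qquad\Omega_\rho\ge-C_1\gamma\,\omega_X,\qquad|b_\rho|\le C\gamma .
\end{equation}

Now let $x\in B(x_0,r)$. Lemma \ref{lem-cancel}(1) gives $\m(x,t)\ge c\,\m(x,2r)\ge c\gamma/4$ for $2r\le t\le r_0$. By \eqref{grad} and \eqref{Gkernel}, for large $\ell$,
\begin{equation}\label{deep}
(\varphi-\sS\varphi)(x)\le\varphi_{<\rho}(x)+C\gamma\le-c\int_{2r}^{\rho/2}\m(x,t)\frac{dt}t+C\gamma\le-c_1\gamma\ell .
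\end{equation}

\subsection*{Step 3: The comparison form}
Let $\delta=\min\{1,4C_1\gamma\}$, so that $c\gamma\le\delta\le C\gamma$. Let $u=\epsilon\,\chi(d(x_0,\cdot)/r_0)\,u_{x_0,r}$. We fix the uniform constant $\epsilon>0$ so small that $dd^cu\ge-\frac14\omega_X$ on $X$ and $2\epsilon\delta\le c_1\gamma/4$. Set
\[
\Theta=\delta(\Omega+dd^cu)+(1-\delta)\Omega_\rho,\qquad\psi=\delta(\varphi-u)+(1-\delta)(\varphi-\sS\varphi),
\]
and $\alpha=\delta b+(1-\delta)b_\rho$. By \eqref{decomp} and \eqref{reg}, $\omega=\Theta+d(d^c\psi+\alpha)$, with
\[
|\alpha|\le C\delta,\qquad\Theta\ge\tfrac12\delta\,\omega_X\ \text{ on }X,\qquad\Theta\ge c\,\delta r^{-2}\omega_X\ \text{ on }B(x_0,r).
\]
In particular Lemma \ref{lem-comp} applies with $\lambda=c/\delta$.

Put $L=c_1\gamma\ell/8$. Since $\psi=(\varphi-\sS\varphi)+\delta\sS\varphi-\delta u$ and $\sS\varphi\le C$, estimate \eqref{deep} gives
\[
\psi\le-c_1\gamma\ell+C\delta+2\epsilon\delta\ell\le-4L\qquad\text{on }B(x_0,r).
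\]
On the other hand, $u\le0$ implies
\[
U:=\{\psi<-2L\}\subset\{\varphi<-L/\delta\}\cup\{|\varphi-\sS\varphi|>L\}.
\]
We have $L/\delta\ge c\ell$. By \eqref{phisplit}, if $t=r^{c'}$ with $c'>0$ a small uniform constant, the first set on the right lies in $\{|\varphi_{<t}|>1\}$. So its volume is at most $Ct^2$. By \eqref{smooth} and \eqref{phisplit}, the second set has volume at most $C\rho/L\le Cr^{1/4}$. Thus $|U|\le Ce^{-c\ell}$, and \eqref{entropy} gives $\sigma(U)\le C\ell^{-q}$.

\subsection*{Step 4: Completion of the proof}
Apply Lemma \ref{lem-comp}(1) with $t=4L$. The function $h$ equals $1$ on $B(x_0,r)$, and outside $U$ it is at most $e^{-2\lambda L}\le e^{-c\ell}$. Therefore
\[
c\gamma^2\le c'\delta r^{-2}\nu(B(x_0,r))\le\int_Xh\,\Theta\wedge\omega\le2\sigma(U)+2Ve^{-c\ell}\le C\ell^{-q}.
\]
This says $\Gamma\le C$, which is the first assertion. Since $q>2$,
\[
|\varphi(x)|\le C\int_X\frac{d\nu(y)}{d(x,y)^2}\le C+C\int_0^{r_0}\m(t)\frac{dt}t\le C .
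\]
Finally, Lemma \ref{lem-comp}(2), applied to \eqref{decomp} with $\lambda=(1+\kappa^2)^{-1}$, gives \eqref{trace}. This proves Theorem \ref{thm-pot}, and with it Theorem \ref{thm-geom}(1). \qed

\section{Sobolev-type inequality with optimal exponent}\label{sect-sob}

\subsection{Proof of Theorem \ref{thm-geom} and Corollary \ref{cor}}
\subsection*{Step 1: $L^\infty$ estimate for an auxiliary Monge--Amp\`ere equation}
Let $D=B(x,r_1)$, where $r_1\le r_0/4$ is small and depends only on $(J,\Omega)$. The defining function $\varrho=|z|^2-r_1^2$ satisfies $dd^c\varrho\ge\omega_X$, so $D$ is strictly pseudoconvex. By Pli\'s \cite[Theorem 1]{P}, for each positive $h\in C^\infty(\bar D)$ there is $\phi\in C^\infty(\bar D)$ with
\begin{equation}\label{aux}
W:=dd^c\phi>0,\qquad(W')^2=h\,\omega^2,\qquad\phi|_{\partial D}=0 .
\end{equation}
The maximum principle gives $\phi<0$ in $D$.

\begin{lem}\label{lem-aux}
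If $h\le2$, then $\sup_D|\phi|\le C\big(\int_Dh\,d\sigma\big)^{\frac12-\frac1q}$.
\end{lem}

As in \cite{WWZ}, we pass through an inequality of Moser--Trudinger type. The extra difficulty is that $W'$ is not closed.

\begin{proof}
For $0<s<\sup|\phi|$ let $w=(-\phi-s)_+$, extended by zero, and put
\[
E=\int w\,W^2,\qquad I=\int w|d\phi|^2dV,\qquad a(s)=\int_{\{w>0\}}h\,d\sigma .
\]
We first compare $E$ with $\int wh\,d\sigma$. Two integrations by parts give
\[
I\le\int w\,d\phi\wedge d^c\phi\wedge dd^c\varrho=\frac12\int w^2\,W\wedge dd^c\varrho=\int w\,d\phi\wedge d^c\varrho\wedge W .
\]
The form $d\phi\wedge d^c\varrho-d\varrho\wedge d^c\phi$ is anti-invariant. By \eqref{nij}, its product with $W$ is bounded by $Cr_1|d\phi|^2dV$. Moreover, as $-r_1^2\le\varrho\le0$,
\[
\int w\,d\varrho\wedge d^c\phi\wedge W=\int_{\{w>0\}}\varrho\,d\phi\wedge d^c\phi\wedge W-\int\varrho\,w\,W^2\le r_1^2E .
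\]
Hence $I\le r_1^2E+Cr_1I$. Also $W^2=h\,d\sigma+|\sN(d\phi)|^2dV$. For small $r_1$ we conclude that
\begin{equation}\label{energy}
I\le2r_1^2E\le E,\qquad\int wh\,d\sigma\le E\le2\int wh\,d\sigma .
\end{equation}

Next let $y\in D$, $r=e^{-\ell}\le r_0$, $u=u_{y,r}$ and $\epsilon>0$. The function $f=(w+\epsilon u)_+$ has compact support in $D$, and $w-2\epsilon\ell\le f\le w$. By Stokes' formula,
\[
\int f\big(W^2-\epsilon^2(dd^cu)^2\big)=\int df\wedge d^cf\wedge(W+\epsilon\,dd^cu)\ge0 .
\]
Lemma \ref{lem-bar} gives $(dd^cu)^2\ge0$ on $D$, and $(dd^cu)^2\ge cr^{-4}dV$ on $B(y,r)$. Choosing $\epsilon=(E/\ell)^{1/3}$ and using \eqref{smooth}, we find
\[
\sS_rw(y)\le C(\epsilon\ell+E\epsilon^{-2})\le C_2E^{1/3}\ell^{2/3}.
\]
The function $\tilde w=(w-E^{1/3})_+$ satisfies $\int|d\tilde w|^2dV\le E^{-1/3}I\le E^{2/3}$. Hence $\|\tilde w-\sS_r\tilde w\|_{L^1(dV)}\le CrE^{1/3}$, and Chebyshev's inequality gives
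\[
\big|\{w>(C_2\ell^{2/3}+2)E^{1/3}\}\big|\le Ce^{-\ell}.
\]
By \eqref{entropy}, $\sigma(\{w>tE^{1/3}\})\le Ct^{-3q/2}$ for large $t$, and hence for all $t>0$. Now \eqref{energy} yields
\[
E\le2E^{1/3}\int_0^\infty\min\{a(s),Ct^{-3q/2}\}\,dt\le CE^{1/3}a(s)^{1-\frac2{3q}} .
\]
Thus, with $\vartheta=\frac12-\frac1q>0$,
\[
t\,a(s+t)\le E\le C_3\,a(s)^{1+\vartheta}\qquad(t>0).
\]
Increasing $s$ by $2C_3a(s)^\vartheta$ therefore at least halves $a(s)$. Summing these increments, starting from $s$ arbitrarily close to $0$, proves the lemma.
\end{proof}

\subsection*{Step 2: The Sobolev-type inequality}
Let $v$ be Lipschitz with compact support in $D$, and let $\phi$ solve \eqref{aux}. The arithmetic--geometric mean inequality gives $W\wedge\omega=W'\wedge\omega\ge\sqrt h\,d\sigma$. Stokes' formula gives
\[
\int\frac{v^2}{-\phi}\,W\wedge\omega=\int\Big\langle2\frac v\phi\,dv-\frac{v^2}{\phi^2}\,d\phi,\,d\phi\Big\rangle\le\E(v).
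\]
So $\int v^2\sqrt h\,d\sigma\le\sup|\phi|\,\E(v)$. Suppose that $v=1$ on a compact set $Z\subset D$, and let $h$ decrease to the indicator function of $Z$. Since $\frac12+\frac1q=\frac2p$, Lemma \ref{lem-aux} shows that
\[
\sigma(Z)^{2/p}\le C\E(v).
\]

For a general Lipschitz $v$ with compact support in $D$, apply this to Maz'ya's truncations $\min\{1,(2^{1-j}|v|-1)_+\}$, $j\in\mathbb Z$. Their differentials are carried by disjoint sets. As $p\ge2$,
\[
\|v\|_{L^p(\sigma)}^2\le C\sum_j4^j\sigma(\{|v|\ge2^j\})^{2/p}\le C\E(v).
\]
Finally take a fixed partition of unity $\{\zeta_i\}$ subordinate to finitely many balls of radius $r_1$. For Lipschitz $v$ on $X$ we have $\E(\zeta_iv)\le2\E(v)+C\int v^2d\nu$. The last integral is controlled by \eqref{trace}. Summing over $i$ and using density proves \eqref{sob}.

\subsection*{Step 3: Geometric consequences}
These follow by the usual arguments. For $R\le1$, inserting $v=(R-d_\omega(x,\cdot))_+$ into \eqref{sob} gives
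\[
\sigma(B_\omega(x,R))\ge cR^2\,\sigma(B_\omega(x,R/2))^{2/p}.
\]
Since $\omega$ is smooth, $\sigma(B_\omega(x,2^{-j}R))^{(2/p)^j}\to1$ as $j\to\infty$. Iteration therefore gives $\sigma(B_\omega(x,R))\ge cR^{2p/(p-2)}$, and $\frac{2p}{p-2}=\frac{4q}{q-2}$. As $\sigma(X)=V$, this bounds the number of disjoint balls of any given radius. The diameter bound and Gromov--Hausdorff precompactness follow.

Inequality \eqref{sob} also implies $H_\omega(x,x,t)\le Ct^{-p/(p-2)}$ for $t\le1$; see \cite[Theorem 4.2.1]{Z}. Integrating over $X$ at $t=(1+\lambda_k)^{-1}$ gives the eigenvalue bound. This proves part (3) and Corollary \ref{cor}.

\subsection*{Step 4: The Poincar\'e inequality and Green's function}
Assume $e^F\ge f_0$. Given $\epsilon>0$, choose a connected smooth domain $D_\epsilon\Subset\{f_0>0\}$ with $|X\setminus D_\epsilon|\le\epsilon$. Since $|dv|^2\le\tau|\nabla v|^2_\omega$ and $\int\tau\,dV=V$, the Cauchy--Schwarz inequality gives
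\[
\int_{D_\epsilon}|dv|\,dV\le C_\epsilon\,\E(v)^{1/2}.
\]
Subtract from $v$ its $dV$-average over $D_\epsilon$. By the $L^1$ Poincar\'e inequality of $(D_\epsilon,g_X)$, there is $C'_\epsilon$ such that $U=\{|v|>C'_\epsilon\E(v)^{1/2}\}$ has $|U|\le2\epsilon$. Then
\[
\|v\|^2_{L^2(\sigma)}\le\sigma(U)^{1-2/p}\|v\|_{L^p(\sigma)}^2+C''_\epsilon\,\E(v).
\]
By \eqref{entropy} we can fix $\epsilon$ so small that the first term on the right is absorbed in \eqref{sob}. As $\|v-\bar v\|_{L^p(\sigma)}\le2\|v\|_{L^p(\sigma)}$, the first inequality of (4) follows. By \cite[Theorem 2.1 and Remark 2.5]{ZZ}, on any closed Riemannian manifold this inequality is quantitatively equivalent to the weak $L^{p/2}$ bound on Green's function. \qed

\begin{rem}[Optimality]\label{rem-opt}
The exponents in Theorem \ref{thm-geom}(2),(3) cannot be improved even on K\"ahler surfaces; see \cite[Remark 3.4]{ZZ} and \cite[Example 3.1]{GS}. We now show that (4) fails without a lower bound on $e^F$, even if $e^F$ is bounded above. In particular the term $v^2$ in \eqref{sob} cannot be traded for the normalization $\bar v=0$. We use the Liouville domains with disconnected boundary of Geiges \cite{Ge} and Mitsumatsu \cite{M}.

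Let $Y$ be the mapping torus of a matrix in $SL_2(\mathbb Z)$ with trace greater than $2$. It has a coframe $dt,\eta_1,\eta_2$ with $d\eta_1=-dt\wedge\eta_1$ and $d\eta_2=dt\wedge\eta_2$. On $[-1,1]_r\times Y$ put $e_1=dr-3r\,dt$ and $e_2=dt$, and define $J$ by $Je_i=\eta_i$. For a function $f(r)$ let
\[
\alpha_f=f'\eta_1+(3rf'-4f)\eta_2 .
\]
Then $d\alpha_f=\sum M_{ij}\,e_i\wedge\eta_j$ with $M_{12}=M_{21}=3rf''-f'$, so $d\alpha_f$ is $J$-invariant. Take $f=\frac12r^2-\frac\epsilon4\chi(2|r|)$ and $\omega_\epsilon=d\alpha_f$. For $|r|\le\frac14$, and for all $r$ when $\epsilon=0$,
\[
M=\begin{pmatrix}1&2r\\2r&7r^2+\epsilon\end{pmatrix},\qquad\det M=3r^2+\epsilon .
\]
Thus $\omega_\epsilon$ is $J$-compatible for $0<\epsilon\le\epsilon_1$, with $\epsilon_1$ small.

On $\{r=\pm1\}$ we have $\alpha_f\wedge d\alpha_f=\pm2\,\eta_1\wedge dt\wedge\eta_2$, so both boundary components are convex. Every closed contact three-manifold has a concave filling \cite{EH}. Attach one to each component, and extend $J$ compatibly. On the resulting closed manifold the forms $\omega_\epsilon$ lie in $\mathcal K(J,\Omega)$ with $\Omega=\omega_{\epsilon_1}$, and $\omega_\epsilon^2\le C\Omega^2$.

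For $|r|\le\frac14$ one computes $\langle dr,dr\rangle=(4r^2+\epsilon)\,e_1\wedge\eta_1\wedge e_2\wedge\eta_2$. Let $v=r/\sqrt\epsilon$ on $\{|r|\le\sqrt\epsilon\}$, extended by $\pm1$ on the two sides. Then $\E(v)\le C\sqrt\epsilon$, while the variance of $v$ stays bounded below. Hence $\lambda_1(\omega_\epsilon)\le C\sqrt\epsilon\to0$.
\end{rem}

\section{The Calabi--Yau equation}\label{sect-CY}

Let $\omega\in\mathcal K(J,\Omega)$ solve \eqref{CY}. Constants $C$ may now depend on the smooth function $F$, so Theorem \ref{thm-geom} applies in full with any $q$. We use two results of Tosatti, Weinkove and Yau.

First, their second order computation \cite[Lemma 3.2]{TWY} gives
\[
\tau\,\Delta_\omega\log\tau\ge-A\,\tau\tr_\omega\omega_X-C .
\]
Here $A\ge0$ is determined by a bound for the curvature and torsion of the canonical connection of $(g_X,J)$. It is locally bounded in $(J,\Omega)$ and \emph{independent of $F$}, which enters only through its Laplacian for $(g_X,J)$ in the last term. Since $\tau\ge C^{-1}$ by \eqref{CY}, we obtain
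\begin{equation}\label{second}
dd^c\log\tau\wedge\omega\ge-A\,d\nu-C\,d\sigma .
\end{equation}

Second, define $\tilde\varphi$ by
\begin{equation}\label{twy}
\Delta_\omega\tilde\varphi=4-4\,\frac{\omega\wedge\Omega}{\omega^2},\qquad\sup_X\tilde\varphi=0 .
\end{equation}
By \cite[Theorem 1]{TWY}, all $C^k$ norms of $\omega$ are bounded in terms of $J,\Omega,F$ and $\int_Xe^{-\tilde\varphi}\Omega^2$. In general $\tilde\varphi$ differs from our $\varphi$.

\begin{thm}\label{thm-int}
Let $(J,\Omega)$ be any tamed pair, and let $\kappa$ be as in Theorem \ref{thm-ddc}.
\begin{itemize}
\item[(1)] If $s>0$ and $s(A+1)^2\kappa^2\le2$, then $\|\omega\|_{L^{1+s}(dV)}\le C(s,J,\Omega,F)$.
\item[(2)] If $(A+1)\kappa\le1$, then $\|\omega\|_{C^k}\le C(k,J,\Omega,F)$ for all $k$.
\end{itemize}
\end{thm}

\begin{proof}
Let $w=\log\tau-(A+1)\varphi$. By \eqref{decomp}, $d(d^c\varphi+b)\wedge\omega=d\sigma-d\nu$. So \eqref{second} gives
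\[
d\big(d^cw-(A+1)b\big)\wedge\omega\ge d\nu-C\,d\sigma .
\]
Multiply by $e^{sw}$ and integrate by parts:
\[
\int_Xe^{sw}(d\nu-C\,d\sigma)\le-s\int_Xe^{sw}\big\langle dw,dw+(A+1)Jb\big\rangle\le\frac s4(A+1)^2\kappa^2\int_Xe^{sw}d\nu .
\]
Under the hypothesis of (1), the right side is absorbed. Since $|\varphi|\le C$ by Theorem \ref{thm-pot}, we get $\int\tau^{1+s}dV\le C\int\tau^sdV$. H\"older's inequality then proves (1).

In case (2) we may take $s=2$. The right side of \eqref{twy} is then bounded in $L^3(\sigma)$. Theorem \ref{thm-geom}(4) with $q=8$ bounds $G_\omega(x,\cdot)$ in weak $L^{8/5}(\sigma)$, and hence in $L^{3/2}(\sigma)$. Green's formula now bounds the oscillation of $\tilde\varphi$, and \cite[Theorem 1]{TWY} applies.
\end{proof}

\subsection{Proof of Theorem \ref{thm-CY}}
\subsection*{Step 1: A priori estimates}
For the K\"ahler pair $(J_0,\Omega_0)$ we have $N=0$ and $\Omega_0''=0$. Along any sequence of tamed pairs converging smoothly to it, $A$ stays bounded and $\kappa\to0$ by Theorem \ref{thm-ddc}. So the hypothesis of Theorem \ref{thm-int}(2) holds on a neighbourhood $\mathcal U$. Neither $A$ nor $\kappa$ involves $F$. This proves (1).

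\subsection*{Step 2: Control of the cohomology class}
Let $\mathcal H_0$ be the space of real parts of $J_0$-holomorphic $2$-forms. By the Hodge index theorem, $\mathcal H^+\cong\mathbb R\Omega_0\oplus\mathcal H_0$ is a maximal positive subspace for the intersection form. Choose a closed ball $\mathcal B\subset\mathcal H_0$ about $0$ and a path-connected neighbourhood $\mathcal U'$ of $J_0$ with $\mathcal U'\times(\Omega_0+\mathcal B)\subset\mathcal U$.

Suppose $J\in\mathcal U'$, and $\omega$ is a $J$-compatible symplectic form with $[\omega]\in\mathcal H^+$. Since $\Omega_0$ tames $J$, we have $\int\omega\wedge\Omega_0>0$. So $[\omega]=a[\Omega_0+\theta]$ with $a>0$ and $\theta\in\mathcal H_0$. For $J$ close to $J_0$ we also have $\|\omega\|_{L^1}\le C_0\,a$, where $C_0$ denotes constants depending only on $(J_0,\Omega_0)$. As $\theta$ is $J_0$-anti-invariant,
\[
a\|\theta\|_{L^2}^2=\int_X\omega\wedge\theta\le C_0\,a\,\|J-J_0\|_{C^0}\|\theta\|_{C^0}.
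\]
The space $\mathcal H_0$ is finite-dimensional. So after shrinking $\mathcal U'$, independently of $\omega$, we have $\theta\in\mathcal B$. Thus (1) applies to $\omega/a\in\mathcal K(J,\Omega_0+\theta)$. The identity $\int\omega^2=a^2\int(\Omega_0+\theta)^2$ bounds $a$ above and below in terms of the total volume.

\subsection*{Step 3: The continuity method}
This step follows Donaldson \cite{Do}. Join $J_0$ to $J$ by a path $J_t$ in $\mathcal U'$, and let $\mu_t=(1-t)\Omega_0^2+t\mu$. Let $\mathcal T$ be the set of $t\in[0,1]$ for which some $J_t$-compatible symplectic form $\omega_t$ satisfies $[\omega_t]\in\mathcal H^+$ and $\omega_t^2=\mu_t$. Then $0\in\mathcal T$. The data range over a compact set, so $\mathcal T$ is closed by Steps 1 and 2.

Openness is \cite[Proposition 1]{Do}, and we recall the reason. Vary $\omega_t$ by $\theta+d\alpha$, with $\theta\in\mathbb R\Omega_0\oplus\mathcal H_0$. The linearization of $\omega\mapsto(\omega^2,\omega'')$ is the self-dual part of $\theta+d\alpha$ for the metric of $\omega_t$. The cokernel of $d^+$ is the space of self-dual harmonic forms, onto which any maximal positive subspace projects isomorphically. So the linearization is surjective. In the gauge $d^*\alpha=0$ the system is elliptic, and the implicit function theorem gives smooth solutions for nearby $t$. Hence $1\in\mathcal T$.

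Finally, let $\omega_1,\omega_2$ be two solutions. They are positive $J$-invariant forms with the same square, so $(\omega_1-\omega_2)^2\le0$ pointwise, with equality only where $\omega_1=\omega_2$. But $[\omega_1-\omega_2]\in\mathcal H^+$ has nonnegative square. Thus $\omega_1=\omega_2$. \qed

\end{document}
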